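\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tY}{\widetilde{\mathcal Y}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Fl}{\mathrm{Floer}}
\newcommand{\Caps}{\mathrm{Cap}}
\def\co{\colon\thinspace}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

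\title{Cohomological splitting of Hamiltonian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Lalonde--McDuff conjecture asserts that the rational Serre spectral sequence of a Hamiltonian fibration with closed fibre degenerates. We prove it over every base when the fibre is spherically nonnegative, which includes all monotone, Calabi--Yau and symplectically aspherical manifolds. For an arbitrary closed fibre, we prove it over every base with vanishing second Betti number. Floer theory, indexed by all choices of data at once, extends the cochains of the fibre to a local system on the Borel construction of the free loop space of the base, and we show that the existence of such an extension forces degeneration. The case in which both the fibre and the base are arbitrary is not proved here.
\end{abstract}
\maketitle
\tableofcontents

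\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold. A \emph{Hamiltonian fibration} is a fibre bundle $\pi\co E\to B$ over a connected CW complex, with fibre $M$ and structure group $G=\Ham(M,\omega)$. It is said to \emph{c-split} if the restriction map
\[
H^*(E;\bQ)\to H^*(M;\bQ)
\]
is surjective. Equivalently, the Serre spectral sequence degenerates, so that $H^*(E;\bQ)$ is isomorphic to $H^*(M;\bQ)\otimes H^*(B;\bQ)$ as a module over $H^*(B;\bQ)$. Lalonde and McDuff \cite{LM} asked whether every Hamiltonian fibration c-splits, and the affirmative answer has become known as the c-splitting conjecture. This paper proves the conjecture over all bases for the fibres whose Floer theory in families is accessible by classical transversality (Theorem~\ref{thm-main}), and for all fibres over bases with $b_2=0$ (Theorem~\ref{thm-general-fibre}).

The earlier results that we know of restrict the cohomology ring of the fibre, the structure group, or the geometry of the base. Blanchard \cite{Blanchard} proved splitting for fibres with the hard Lefschetz property. For compact structure groups, splitting is the equivariant formality theorem of Kirwan and Atiyah--Bott \cite{Kirwan,AB}. Over $S^2$ it is due to Lalonde, McDuff and Polterovich \cite{LMP,McDuff}, who used the Seidel representation \cite{Seidel}; an integral version was obtained in \cite{AMS}. The paper \cite{LM} treats, among others, bases of dimension at most three and products of projective spaces. Further cases are in \cite{Kedra}, and Bai, Pomerleano and Xu \cite{BPX} treat families over rationally connected varieties. In comparison, our argument has two features:
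\begin{enumerate}
\item No hypothesis is made on the ring $H^*(M;\bQ)$, and no reduction of the structure group is needed.
\item The base may have any dimension, and need not contain any holomorphic curves.
\end{enumerate}

\subsection{An outline of the construction}

Our bookkeeping of Floer data resembles that in the construction of the Fukaya category with supports by Abouzaid, Groman and Varolgunes \cite{AGV} (see also \cite{AGV2}). Instead of selecting Floer data, they record all regular data together with all higher homotopies between them. They show that forgetting the data is an equivalence onto a space of domains, and transport the Floer functor along this forgetful map. Because nothing has been selected, the symmetries of the problem act on the outcome.

We record Floer data in a similar way, with a larger space of domains. For us a domain is a circle, \emph{with no marked point}, together with a map to $B$. The space of such objects is the Borel construction
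\begin{equation}\label{eq:borel}
\cY=(\cL B\times S^\infty)/S^1
\end{equation}
of the free loop space. Each of its points determines a Hamiltonian fibration over a circle, whose Floer complex is generated by the horizontal sections of a connection. These complexes form a local system $\cF$ on $\cY$. Over the constant loops $B\times\CP^\infty\subset\cY$ every circle bounds a canonical disc, and counting sections over these discs relates $\cF$ to the cochains of the fibres of $\pi$.

The rest of the proof is topological. One may assume that $B$ is simply connected. Let $u$ be the generator of $H^2(\CP^\infty)$. Goodwillie \cite{Goodwillie} showed that inverting $u$ makes the cohomology of $\cY$ that of a single fixed point. On the universal cover $\tY$ slightly more survives, namely a polynomial ring in $b_2(B)$ variables. The lifts of one constant loop are indexed by $\pi_2(B)$, and they give a Zariski dense set of points of this ring. The differentials in the spectral sequence of $\cF$ vanish at these points, so they vanish after inverting $u$. Since the cohomology of $B\times\CP^\infty$ has no $u$-torsion, they vanish over the constant loops.

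Floer theory in families goes back to Hutchings \cite{Hutchings} and Savelyev \cite{Savelyev}, and we use Pardon's simplicial formulation of higher continuation maps \cite{Pardon}. The translation of equivariant parameters by $\pi_2(B)$, which appears in Lemma~\ref{lem-dense}, is familiar from the shift operators of Hamiltonian torus actions \cite{Iritani}.

\subsection{The main results}

As in \cite{AGV}, we call $M$ \emph{spherically nonnegative} if $c_1(A)\geq0$ for each $A\in\pi_2(M)$ of positive area. This holds if $c_1=\lambda[\omega]$ on $\pi_2(M)$ for some $\lambda\geq 0$, and if $\omega$ vanishes on $\pi_2(M)$. The following result is proved at the end of Section~\ref{sec:floer-system}.

\begin{thm}\label{thm-main}
If $M$ is spherically nonnegative, then every Hamiltonian fibration with fibre $M$ c-splits.
\end{thm}

When $\pi_2(B)$ is finite, the Floer local system can be replaced by a single count of closed curves, which is available for every $M$. This is carried out in Section~\ref{sec:general}.

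\begin{thm}\label{thm-general-fibre}
Let $M$ be any closed connected symplectic manifold. A Hamiltonian fibration with fibre $M$ c-splits whenever its classifying map induces zero from $H_2(B;\bQ)$ to $H_2(BG;\bQ)$. In particular, it c-splits if $H_2(B;\bQ)=0$, if $\pi_1(G)$ is a torsion group, or if the structure group lifts to the universal cover of $G$.
\end{thm}

We do not prove the conjecture when both hypotheses fail. What is missing is a virtual version of Proposition~\ref{prop-floer}, as explained in Section~\ref{sec:remark}.

The paper is organized as follows. Section~\ref{sec:computations} illustrates the two topological mechanisms on examples. Section~\ref{sec:prelim} reduces to simply connected bases and fixes conventions on local systems. Section~\ref{sec:loops} proves a splitting criterion (Theorem~\ref{thm-criterion}) which involves no symplectic geometry. Sections~\ref{sec:indexing} and~\ref{sec:floer-system} verify its hypothesis by Floer theory. Section~\ref{sec:general}, which does not depend on those two sections, treats arbitrary fibres.

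\section{Basic computations}\label{sec:computations}

The two examples below are not used in the proofs.

\subsection{A twisted family of spheres}
Let $B=S^3\times S^3$ and $Y=T^2\times\CP^2$. Write $y_1,y_2$ for the generators of $H^1(T^2)$, and let $L\to Y$ be the pullback of the hyperplane bundle, with Euler class $u$ and Thom class $U$. Since $S^3$ is rationally an Eilenberg--MacLane space, there are an integer $N\neq0$ and a map from the Thom space of $L$ to $B$ which pulls the two generators back to $Ny_1U$ and $Ny_2U$. On the zero section this map has non-zero degree, because $y_1y_2u^2\neq0$.

We have thus found an $S^2$-bundle over $Y$, mapping to $B$, in which one section is constant and another dominates $B$. This is impossible for the two polar sections of a trivial bundle, since they are homotopic. Proposition~\ref{prop-spheres} shows that there are enough such families in every simply connected finite complex with finite $\pi_2$.

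\subsection{The two-sphere}
The minimal model of $B=S^2$ has generators $x,v$ of degrees $2,3$, with $dv=x^2$. The model recalled in Section~\ref{sec:localization} gives
\[
H^*(\tY;\bQ)\cong\bQ[u,x,z]/(x^2+uz),\qquad |z|=2.
\]
Inverting $u$ eliminates $z$ and leaves $\bQ[x,u^{\pm1}]$. The relation $x^2=0$ of the base has disappeared, and the answer is the one we would get for $B=\CP^\infty$. In this sense every simply connected base behaves like the classifying space of a torus.

\section{Preliminaries}\label{sec:prelim}

\subsection{Changing the base}
Since $G$ is connected, the second page of the Serre spectral sequence of $\pi$ is the free module $H^*(M;\bQ)\otimes H^*(B;\bQ)$. If $d_2,\dots,d_{r-1}$ vanish, then $d_r$ is given by a matrix with entries in $H^r(B;\bQ)$, and this matrix is natural under pullback. The next lemma is standard; compare \cite{LM}.

\begin{lem}\label{lem-base-change}
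\begin{enumerate}
\item A pullback of a c-split fibration c-splits.
\item If $B'\to B$ is injective on rational cohomology and the pullback of $\pi$ to $B'$ c-splits, then $\pi$ c-splits.
\item If $\pi$ c-splits over every finite connected subcomplex, then it c-splits.
\end{enumerate}
\end{lem}
\begin{proof}
The first assertion follows from the definition, and the second from naturality of the first non-zero differential. For the third, c-splitting means that $H_*(M;\bQ)\to H_*(E;\bQ)$ is injective, and any null-homology lies over a finite subcomplex.
\end{proof}

The space $BG$ is simply connected. A map to it from a finite connected complex therefore extends to a finite simply connected complex, obtained by attaching $2$-cells. We may replace the latter by an open regular neighbourhood in a Euclidean space, and smooth the bundle. Hence, until the end of Section~\ref{sec:floer-system}, we assume that \emph{$B$ is a simply connected manifold of the homotopy type of a finite complex}, and that $\pi$ is smooth. We fix points $b_0\in B$ and $p_0\in\CP^\infty$, and identify $M$ with the fibre over $b_0$.

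\subsection{Local systems of complexes}
Let $\Lambda$ be a field of characteristic zero and $K$ a semisimplicial set. For a $k$-simplex $\sigma$, we write $\sigma(i)$ for its vertices and $\sigma[i,j]$ for the face spanned by the vertices $i,\dots,j$.

\begin{defin}
A \emph{local system} $\cF$ on $K$ consists of a finite-dimensional $\bZ/2$-graded $\Lambda$-vector space $F_z$ for each vertex $z$, and a map $m_\sigma\co F_{\sigma(k)}\to F_{\sigma(0)}$ of parity $k+1$ for each $k$-simplex $\sigma$, such that
\begin{equation}\label{eq:MC}
\sum_{i=1}^{k-1}\pm\, m_{\partial_i\sigma}+\sum_{j=0}^k\pm\, m_{\sigma[0,j]}\,m_{\sigma[j,k]}=0.
\end{equation}
Thus vertices carry differentials and edges carry chain maps. We require these chain maps to be quasi-isomorphisms.
\end{defin}

The signs are those of the differential graded nerve; see \cite{BS,Pardon}. The cochain complex of $\cF$ is $C^*(K;\cF)=\prod_\sigma F_{\sigma(0)}$, with differential
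\begin{equation}\label{eq:D}
(Dc)(\sigma)=\sum_{i=1}^{k}\pm\, c(\partial_i\sigma)+\sum_{j=0}^k\pm\, m_{\sigma[0,j]}\,c(\sigma[j,k]).
\end{equation}
The Alexander--Whitney product makes it a right differential module over $C^*(K;\Lambda)$. Local systems and their cochains pull back along maps of semisimplicial sets, and we keep the letter $\cF$ for all pullbacks.

Let $F^p$ be the subcomplex of cochains which vanish on simplices of dimension less than $p$. This filtration is complete. It gives a natural spectral sequence of $H^*(K;\Lambda)$-modules with $E_2^p=H^p(K;\cH)$, where $\cH$ is the ordinary local system of cohomology groups of the complexes $F_z$.

Assume now that $K$ is connected and that $\cH$ is constant with fibre $V$, so that $E_2=V\otimes H^*(K;\Lambda)$. We say that $\cF$ \emph{splits} over $K$ if restriction to a vertex $H^*(K;\cF)\to V$ is surjective.

\begin{lem}\label{lem-split}
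The local system $\cF$ splits if and only if $d_r=0$ for all $r\geq2$. In that case, if the classes $v_j\in H^*(K;\cF)$ lift a basis of $V$, every element of $H^*(K;\cF)$ has the form $\sum_j v_j\cup\gamma_j$ with $\gamma_j\in\prod_pH^p(K;\Lambda)$.
\end{lem}
\begin{proof}
Suppose that $\cF$ splits. Multiplication by cocycles representing the $v_j$ is a filtered chain map $V\otimes\prod_pC^p(K;\Lambda)\to C^*(K;\cF)$, which is an isomorphism on the second page. Hence all $d_r$ with $r\geq2$ vanish, and the map is a quasi-isomorphism by the comparison theorem for complete filtrations \cite[Theorem~5.5.11]{Weibel}.

Conversely, suppose that these differentials vanish. An element of $V=E_2^0$ is represented by a cochain $c$ with $Dc\in F^2$. If $Dc\in F^r$, then $Dc$ represents zero in $E_r^r=E_2^r$, so we can achieve $Dc\in F^{r+1}$ by adding to $c$ an element of $F^{r-1}$. These corrections converge, and the limit is a cocycle.
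\end{proof}

\section{Local systems over the loop space}\label{sec:loops}

Let $S_p$ be the fibre of $S^\infty\to\CP^\infty$ over $p$. A point of the space $\cY$ from Equation~\eqref{eq:borel} is a point $p\in\CP^\infty$ together with a smooth map $S_p\to B$. A smooth $k$-simplex $\sigma$ of $\cY$ accordingly consists of a smooth map from $\Delta^k$ to some $\CP^N$, which determines a circle bundle $S_\sigma\to\Delta^k$, and a smooth map $f_\sigma\co S_\sigma\to B$.

We write $\cY_\bullet$ for the semisimplicial set of smooth simplices which are constant near each vertex. By smooth approximation it has the weak homotopy type of $\cY$. We use the same notation for manifolds and their products with $\CP^\infty$. A local system on one of these spaces means a local system on the corresponding semisimplicial set. The constant loops give maps
\[
M\times\CP^\infty\to E\times\CP^\infty\to B\times\CP^\infty\to\cY,
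\]
and we regard $M$, $E$ and $B$ as the slices over $p_0$.

Let $\cF$ be a local system on $\cY$, and let $V$ be its cohomology at the vertex $(b_0,p_0)$. Over $M$ the system is pulled back from a point, so that $H^*(M;\cF)=V\otimes H^*(M;\Lambda)$. We call a class $\Psi\in H^*(E\times\CP^\infty;\cF)$ \emph{perfect} if its restriction to $M$ defines an isomorphism $H_*(M;\Lambda)\to V$. The purpose of this section is to prove:

\begin{thm}\label{thm-criterion}
If some local system on $\cY$ admits a perfect class, then $\pi$ c-splits.
\end{thm}

\subsection{Inverting the Euler class}\label{sec:localization}
Since the circle action has fixed points and $B$ is simply connected, we have $\pi_1(\cY)=\pi_1(\cL B)=\pi_2(B)$. The universal cover $\tY$ is the Borel construction of the space $\widetilde{\cL B}$ of loops equipped with a homotopy class of capping disc. For $a\in\pi_2(B)$, the constant loop at $b_0$ capped by $a$ is a fixed point, and hence defines a map
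\[
\iota_a\co\CP^\infty\to\tY.
\]
All of these maps lift the inclusion of $\{b_0\}\times\CP^\infty$ in $\cY$. The following is the version for $\tY$ of Goodwillie's theorem \cite{Goodwillie}.

\begin{prop}\label{prop-localization}
The rational cohomology of $\tY$ has finite type, and there is an isomorphism of graded $\bQ[u]$-algebras
\[
H^*(\tY;\bQ)[u^{-1}]\cong\bQ[y_1,\dots,y_q,u^{\pm1}],\qquad |y_i|=2,\quad q=b_2(B).
\]
\end{prop}
\begin{proof}
Let $(\wedge W,d)$ be the minimal Sullivan model of $B$. The space $W$ has finite type and lies in degrees at least $2$, with $\dim W^2=q$ and $dW^2=0$. Let $sW$ be a copy of $W$ with degrees lowered by one, and extend $s$ to a derivation of $\wedge(W\oplus sW)$ of square zero. The theorem of Vigu\'e-Poirrier and Burghelea \cite{VB} states that
\begin{equation}\label{eq:VB}
\bQ[u]\otimes\wedge(W\oplus sW),\qquad \delta u=0,\quad \delta w=dw+u\,sw,\quad \delta(sw)=-s(dw),
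\end{equation}
is a Sullivan model for $\cY\to\CP^\infty$.

The generators of degree one are the closed elements $sW^2$, and the inclusion of $\wedge(sW^2)$ models the map $\cY\to K(\pi_2(B),1)$, whose homotopy fibre is $\tY$. The space $\cL B$ is nilpotent, being a space of maps from a finite complex to a simply connected one \cite[Chapter~II]{HMR}. The homotopy sequence of $\cY\to\CP^\infty$ then shows that $\cY$ is nilpotent, so its fundamental group acts nilpotently on each cohomology group of $\tY$. For a fibration with such an action, the fibre is modelled by the fibre of the relative Sullivan model \cite[Theorem~20.3]{Halperin}. A model for $\tY$ is therefore obtained by setting $sW^2=0$ in \eqref{eq:VB}:
\[
\bQ[u]\otimes\wedge W^2\otimes\wedge(W^{\geq3}\oplus sW^{\geq3}).
\]
It has finite type.

Now invert $u$. For $w\in W^{\geq3}$ we have $sw=u^{-1}(\delta w-dw)$, with $dw\in\wedge W$. We may thus replace the generators $sw$ by the generators $\delta w$. This identifies the localized model with
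\[
\bQ[u^{\pm1}]\otimes\wedge W^2\otimes\wedge(W^{\geq3}\oplus \delta W^{\geq3}).
\]
The differential vanishes on the first two factors, and the last factor has cohomology $\bQ$. Since localization is exact, the result follows.
\end{proof}

\begin{lem}\label{lem-dense}
The maps $\iota_a^*\co H^*(\tY;\Lambda)[u^{-1}]\to\Lambda[u^{\pm1}]$, for $a\in\pi_2(B)$, have no common kernel.
\end{lem}
\begin{proof}
By Proposition~\ref{prop-localization}, a homogeneous element of the source is a power of $u$ times a polynomial in $y_1/u,\dots,y_q/u$. The map $\iota_a^*$ evaluates this polynomial at a point $\xi_a$ of affine $q$-space. We must show that these points are Zariski dense.

Given $c\in H^2(B;\bZ)$, choose a Hermitian line bundle with first Chern class $c$, and a unitary connection $\nabla$ on it. For a capped loop $\gamma$, let $\lambda\in i\bR$ be the integral of the curvature over the cap, so that the holonomy along $\gamma$ is $e^{-\lambda}$. The solutions of
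\[
\nabla_t\,\zeta=\lambda\zeta
\]
along $\gamma$ are then periodic, and they form a complex line. These lines define an $S^1$-equivariant line bundle on $\widetilde{\cL B}$, whose weight at the constant loop capped by $a$ is $\langle c,a\rangle$, up to a universal sign. Its equivariant Chern class, with the appropriate sign, is a class $\hat c\in H^2(\tY;\bQ)$ satisfying
\[
\iota_a^*\hat c=\langle c,a\rangle\,u.
\]

Choose classes $c_1,\dots,c_q$ which form a basis of $H^2(B;\bQ)$. The polynomials $\hat c_1/u,\dots,\hat c_q/u$ define a map from affine $q$-space to itself. By the Hurewicz theorem, it sends the set of points $\xi_a$ onto a lattice of rank $q$, which is Zariski dense. The image of a subvariety of dimension less than $q$ is never dense, so the points $\xi_a$ lie on no such subvariety.
\end{proof}

\subsection{Splitting over the constant loops}

\begin{prop}\label{prop-rigidity}
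If a local system $\cF$ on $\cY$ splits over $\{b_0\}\times\CP^\infty$, then it splits over $B\times\CP^\infty$.
\end{prop}
\begin{proof}
Pull $\cF$ back to $\tY$, where $\cH$ is constant, and invert $u$ on every page of its spectral sequence. Localization is exact, so we again get a sequence of differential modules $\widehat E_r$, each of which is the cohomology of the previous one. It starts with the free module $\widehat E_2=V\otimes R$ over the ring $R=H^*(\tY;\Lambda)[u^{-1}]$. We shall not need to know what it converges to.

We claim that all of its differentials vanish. If those before $d_r$ vanish, then $d_r$ is a matrix with entries in $R$. The pullback of $\cF$ under $\iota_a$ is its restriction to $\{b_0\}\times\CP^\infty$, for every $a$. The spectral sequence of this restriction degenerates by hypothesis and Lemma~\ref{lem-split}. By naturality, each $\iota_a^*$ annihilates each entry of $d_r$, and Lemma~\ref{lem-dense} gives $d_r=0$. This proves the claim.

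The space $B\times\CP^\infty$ is simply connected, so its inclusion in $\cY$ lifts to $\tY$. Suppose that the differentials before $d_r$ vanish in the spectral sequence of $\cF$ over $B\times\CP^\infty$. Then $d_r$ is a matrix with entries in $H^*(B;\Lambda)[u]$. By naturality and the claim, these entries become zero after inverting $u$. Since $u$ is not a zero divisor in this ring, they are zero. We conclude by induction and Lemma~\ref{lem-split}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-criterion}]
Let $\Psi$ be a perfect class for $\cF$, and choose cocycles $\beta_1,\dots,\beta_m$ representing a homogeneous basis of $H^*(M;\Lambda)$. Over $M\times\CP^\infty$ the system $\cF$ is pulled back from $\{b_0\}\times\CP^\infty$. Consider the map
\[
\bigoplus_{j=1}^m C^*(\{b_0\}\times\CP^\infty;\cF)\to C^*(M\times\CP^\infty;\cF),\qquad (c_j)\mapsto\sum_j c_j\cup\beta_j,
\]
where pullbacks under the projections are understood. It is filtered if we shift the filtration of the $j$th summand by the degree of $\beta_j$. It is an isomorphism on the second page by the K\"unneth formula, and is therefore a quasi-isomorphism.

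The restriction of $\Psi$ to $M\times\CP^\infty$ can thus be written as $\sum_j\psi_j\cup\beta_j$. Because $\Psi$ is perfect, the classes $\psi_j$ restrict to a basis of $V$. So $\cF$ splits over $\{b_0\}\times\CP^\infty$. By Proposition~\ref{prop-rigidity} it splits over $B\times\CP^\infty$, and in particular over $B$.

Choose classes $v_j\in H^*(B;\cF)$ which lift a basis of $V$. Their pullbacks to $E$ again lift a basis, so Lemma~\ref{lem-split} gives
\[
\Psi|_E=\sum_j\pi^*v_j\cup\gamma_j,\qquad\gamma_j\in H^*(E;\Lambda).
\]
On $M$, the classes $\pi^*v_j$ restrict to a basis of $V\otimes 1$. Using perfectness a second time, we see that the classes $\gamma_j|_M$ span $H^*(M;\Lambda)$. Surjectivity of the restriction map over $\Lambda$ implies surjectivity over $\bQ$.
\end{proof}

\section{The indexing set of Floer data}\label{sec:indexing}

In this section and the next, $M$ is spherically nonnegative. We take $\Lambda$ to be the Novikov field of series $\sum a_iT^{\lambda_i}$ with $a_i\in\bQ$, $\lambda_i\in\bR$ and $\lambda_i\to+\infty$. Since $\pi$ is Hamiltonian, there is a closed $2$-form $\tau$ on $E$ which restricts to $\omega$ on each fibre \cite[Chapter~6]{MSintro}.

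\subsection{Simplices of Floer data}
Let $\sigma$ be a $k$-simplex of $\cY_\bullet$. The bundle $S_\sigma$ inherits a connection form $\alpha$ from $S^\infty$, which we normalize to have integral $1$ on the fibres. We write $E_\sigma=f_\sigma^*E$, a fibration over $S_\sigma$.

\begin{defin}
A \emph{Floer datum} on $\sigma$ consists of a smooth function $H$ on $E_\sigma$ and an $\omega$-compatible complex structure $J$ on its vertical tangent bundle. Near each vertex, where $\sigma$ is constant, both are required to be independent of the point of $\Delta^k$.
\end{defin}

The closed form $\Omega=\tau-d(H\alpha)$ determines a Hamiltonian connection on $E_\sigma\to S_\sigma$. When $k=0$, we call the horizontal sections over the circle $S_\sigma$ the \emph{orbits} of the datum. After trivializing the fibration and choosing an origin on the circle, these become the $1$-periodic orbits of a Hamiltonian on $M$. None of the definitions below depends on such choices.

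As in \cite[Section~10]{Pardon}, we identify $\Delta^k$ with $\{1\geq x_1\geq\dots\geq x_k\geq0\}$, the $j$th vertex having exactly $j$ coordinates equal to $1$, and use the vector field
\begin{equation}\label{eq:vector-field}
-\sum_i\sin(\pi x_i)\,\partial_{x_i}.
\end{equation}
It is tangent to each face, where it restricts to the field given by the same formula. For $k\geq1$, the possibly broken flow lines from the vertex $k$ to the vertex $0$ form a cube of dimension $k-1$. For each $0<i<k$ this cube has two facets: the lines contained in $\partial_i\Delta^k$, and the lines broken at the vertex $i$.

Given a flow line $\ell\co\bR\to\Delta^k$, parallel transport identifies $\ell^*S_\sigma$ with $\bR\times\bR/\bZ$, up to rotation. In particular this cylinder has a canonical complex structure. We consider finite energy sections $w$ of the pullback of $E_\sigma$ to it which satisfy
\begin{equation}\label{eq:floer}
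(d^\Omega w)^{0,1}_J=0,
\end{equation}
where $d^\Omega w$ is the vertical part of the derivative. For orbits $x$ at $\sigma(0)$ and $y$ at $\sigma(k)$, let $\cM(\sigma;x,y)$ be the space of pairs $(\ell,w)$, modulo translation, where $\ell$ is an interior flow line and $w$ converges to $y$ at $-\infty$ and to $x$ at $+\infty$. For $k=0$ we take $\ell$ to be constant and omit the trivial cylinders, which gives the usual spaces of Floer trajectories.

The \emph{topological energy} of a solution is $\int w^*\Omega$. Since $\Omega$ is closed, this number is locally constant on $\cM(\sigma;x,y)$ and additive under breaking. It differs from the geometric energy by the integral of the curvature along $w$. That integral is bounded in terms of the datum alone, because the flow lines have uniformly bounded length. Gromov--Floer compactness therefore holds below any bound on the topological energy.

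\subsection{Regularity}
Sphere bubbles lie in the fibres of $E_\sigma\to S_\sigma$. By our assumption on $M$, their Chern numbers are nonnegative.

\begin{defin}\label{def-regular}
A Floer datum is \emph{regular} if the following conditions hold on the simplex and on each of its faces:
\begin{enumerate}
\item The space of simple vertical spheres of Chern number zero, parametrized by the circle bundle, is cut out transversely.
\item The components of $\cM(\sigma;x,y)$ of virtual dimension at most one are cut out transversely, and their elements miss these spheres.
\item At a vertex, the orbits are nondegenerate and miss all nonconstant vertical spheres of Chern number at most one.
\end{enumerate}
We write $\Fl_\bullet$ for the semisimplicial set of all pairs consisting of a simplex of $\cY_\bullet$ and a regular Floer datum on it.
\end{defin}

The next lemma plays the role of the statement in \cite{AGV} that forgetting Floer data is a homotopy equivalence.

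\begin{lem}\label{lem-lifting}
Let $\sigma$ be a simplex of $\cY_\bullet$. Compatible regular Floer data on the proper faces of $\sigma$ extend to a regular Floer datum on $\sigma$. Consequently, any section of $\Fl_\bullet\to\cY_\bullet$ over a subcomplex extends to all of $\cY_\bullet$.
\end{lem}
\begin{proof}
For a vertex this is the genericity theorem of Hofer and Salamon \cite{HS}. In positive dimension, the data extend smoothly because they are sections of bundles with contractible fibres. We then perturb them away from the boundary and from small neighbourhoods of the vertices.

A generic perturbation of $J$ achieves the first condition \cite[Chapter~3]{MS}. The spheres of Chern number zero then sweep out the image of a manifold of dimension $\dim E_\sigma-4$.

Next we perturb $H$. The cylinders over the interior flow lines are embedded in $S_\sigma$, they foliate its interior, and each meets the region where perturbations are allowed. On such a cylinder, a variation $h$ of $H$ changes \eqref{eq:floer} by the term $(X_h\otimes\alpha)^{0,1}$. Its value can be prescribed at any point of the graph of $w$ over this region, with $h$ supported nearby. By unique continuation, the universal moduli space is regular. By the same argument, its evaluation map to $E_\sigma$ at a moving marked point is a submersion \cite[Sections~3.4 and~8.3]{MS}. For generic $H$, the moduli spaces are therefore regular and their evaluation maps are transverse to the spheres of Chern number zero. A component of dimension at most one sweeps out a set of dimension at most three, and so misses these spheres.

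The last assertion follows by induction on skeleta.
\end{proof}

\begin{lem}\label{lem-compact}
For a regular Floer datum, no sphere bubbles occur in the compactification of a component of $\cM(\sigma;x,y)$ of dimension at most one.
\end{lem}
\begin{proof}
Remove the bubbles from a limiting configuration. This lowers the total index by twice their total Chern number. Every remaining cylinder is either trivial or has nonnegative virtual dimension. Hence either all bubbles have Chern number zero, or else $k=0$, the total Chern number is one, and the only cylinder is trivial. The last two conditions of Definition~\ref{def-regular} exclude both possibilities.
\end{proof}

\section{The Floer local system}\label{sec:floer-system}

Our goal in this section is to verify the hypothesis of Theorem~\ref{thm-criterion}.

\begin{prop}\label{prop-floer}
If $M$ is spherically nonnegative, there is a local system on $\cY$ which admits a perfect class.
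\end{prop}

\subsection{Counting cylinders}
An orbit $x$ has a $\bZ/2$-graded orientation line $\mathrm o_x$. It is defined by extending the vertical tangent bundle along $x$, as a complex vector bundle, over the disc bounded by the circle, and taking the determinant line of a Cauchy--Riemann operator with the appropriate asymptotics. Different extensions are compared using complex orientations \cite[Chapter~1]{Abouzaid}. This construction does not use an origin on the circle.

For a vertex $z$ of $\Fl_\bullet$, let $F_z=\bigoplus_x\Lambda\otimes\mathrm o_x$, the sum being over its orbits. A rigid element $w$ of $\cM(\sigma;x,y)$ determines, by linear gluing, an isomorphism $\mathrm o_w\co\mathrm o_y\to\mathrm o_x$. We set
\[
m_\sigma=\sum_w T^{\int w^*\Omega}\,\mathrm o_w\co F_{\sigma(k)}\to F_{\sigma(0)}.
\]
The sum converges by compactness.

By Lemma~\ref{lem-compact} and gluing, the one-dimensional moduli spaces have two kinds of ends. At the first kind, the flow line lies in $\partial_i\Delta^k$ for some $0<i<k$. At the second, the cylinder breaks along an orbit at some vertex $j$, with $0\leq j\leq k$. These give the two sums in Equation~\eqref{eq:MC}, with signs from the boundary orientations of the cube of flow lines, as in \cite{Pardon}. For an edge, $m_\sigma$ is a continuation map, and hence a quasi-isomorphism. We have thus defined a local system on $\Fl_\bullet$.

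To transport it to $\cY$, fix a regular datum $(H_0,J_0)$ at the vertex $(b_0,p_0)$, and give each constant simplex at this vertex the constant datum. These data are regular, because their moduli spaces are products of spaces of parametrized Floer trajectories with spaces of flow lines. Over these simplices the local system is constant, and its value is the Floer complex $CF(H_0,J_0)$. Using Lemma~\ref{lem-lifting}, extend this choice to a section of $\Fl_\bullet\to\cY_\bullet$. We let $\cF$ be the pullback of the local system under this section. Its cohomology at $(b_0,p_0)$ is $V=HF(H_0,J_0)$.

\subsection{Counting planes}
Let $\sigma$ be a $k$-simplex of $(E\times\CP^\infty)_\bullet$, and let $e\co\Delta^k\to E$ be its first component. Its image in $\cY_\bullet$ carries the Floer datum $(H,J)$ chosen above. The map $f_\sigma$ now factors through $\pi\circ e$. Hence $E_\sigma$ and $\tau$ extend, by pullback, over the Hermitian line bundle $L_\sigma\to\Delta^k$ whose unit circle bundle is $S_\sigma$.

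\begin{defin}
A \emph{cap datum} on $\sigma$ consists of a $1$-form $\kappa$ on $L_\sigma$ with values in functions on the fibres of the extended fibration, and a compatible vertical complex structure over $L_\sigma$. Outside the open unit disc bundle, these are required to be the radial pullbacks of $H\alpha$ and $J$.
\end{defin}

Fix a smooth nondecreasing function $\rho$ on $\bR$ which vanishes for $s\leq1$ and equals $s$ for $s\geq2$. Each point $p\in\Delta^k\setminus\partial_0\Delta^k$ is the initial point of a half flow line of \eqref{eq:vector-field}, which converges to the vertex $0$. We map the complex line $(L_\sigma)_p$ to $L_\sigma$ by parallel transporting each vector $\xi$ along this half line for time $\rho(\log|\xi|)$. Near the unit disc this map is the inclusion. Near infinity it parametrizes a half-cylinder of the kind considered in Section~\ref{sec:indexing}.

Pull back the fibration and the cap datum to this plane, and use the connection defined by $\tau-d\kappa$. For an orbit $x$ at $\sigma(0)$, let $\cN(\sigma;x)$ be the space of pairs $(p,w)$, where $p$ is an interior point of $\Delta^k$ and $w$ is a solution of \eqref{eq:floer} on $(L_\sigma)_p$ which converges to $x$ and satisfies
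\begin{equation}\label{eq:constraint}
w(0)=e(p).
\end{equation}

We call the cap datum \emph{regular} if the following holds on $\sigma$ and on its faces. First, the analogues of the first two conditions of Definition~\ref{def-regular} hold over $L_\sigma$ and for $\cN(\sigma;x)$. Second, the spaces obtained by replacing \eqref{eq:constraint} by a chain of distinct simple spheres from $w(0)$ to $e(p)$ are cut out transversely.

The proof of Lemma~\ref{lem-lifting} shows that regular cap data extend from the boundary of a simplex. We now perturb $\kappa$ and the complex structure over the open unit disc bundle, which every plane meets in an embedded disc, and use \cite[Chapter~6]{MS} for the chains of spheres. Thus the semisimplicial set $\Caps_\bullet$ of all regular cap data has the same extension property over $(E\times\CP^\infty)_\bullet$ as $\Fl_\bullet$ has over $\cY_\bullet$.

There is again no bubbling in dimension at most one. If the limiting plane still satisfies \eqref{eq:constraint}, this follows as in Lemma~\ref{lem-compact}. Otherwise it is joined to $e(p)$ by a chain of spheres. Passing to the underlying simple chain does not increase the total Chern number. It therefore gives an element of a regular moduli space whose dimension is lower by at least two, which is impossible.

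Let $\Psi(\sigma)\in F_{\sigma(0)}$ be the count of rigid elements of the spaces $\cN(\sigma;x)$, with weights $T^{\int w^*(\tau-d\kappa)}$. The one-dimensional spaces have two kinds of ends:
\begin{enumerate}
\item The point $p$ reaches the interior of a facet $\partial_i\Delta^k$ with $i\geq1$. This contributes $\Psi(\partial_i\sigma)$.
\item The plane breaks along an orbit at a vertex $j$, with $0\leq j\leq k$, into a plane over $\sigma[j,k]$ and a cylinder over $\sigma[0,j]$. For $j\geq1$ this happens as $p$ approaches $\partial_0\Delta^k$. This contributes $m_{\sigma[0,j]}\Psi(\sigma[j,k])$.
\end{enumerate}
Comparing with Equation~\eqref{eq:D}, we find that $\Psi$ is a cocycle on $\Caps_\bullet$. Pulling it back by a section, we obtain a class $\Psi\in H^*(E\times\CP^\infty;\cF)$.

\begin{proof}[Proof of Proposition~\ref{prop-floer}]
It remains to show that $\Psi$ is perfect. Over $M$ the local system is constant, so $\Psi$ restricts to a chain map from the singular chains of $M$ to $CF(H_0,J_0)$. The class of its value on a cycle does not depend on the regular cap data used on that cycle, as one sees by extending two choices over a prism.

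We may therefore use a single generic datum on the plane for all simplices, after making the cycle transverse to the evaluation maps of that datum. With this choice, $\Psi$ counts the planes which are asymptotic to an orbit of $H_0$ and whose centre lies on the cycle. This is the Piunikhin--Salamon--Schwarz map $H_*(M;\Lambda)\to HF(H_0,J_0)$. It is an isomorphism for every closed semipositive manifold \cite{PSS}, \cite[Section~12.1]{MS}; the summand generated by noncontractible orbits is acyclic, by invariance of Floer cohomology. Spherically nonnegative manifolds are semipositive, so $\Psi$ is perfect.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Section~\ref{sec:prelim}, it suffices to treat a smooth fibration over a simply connected manifold of finite homotopy type. In that case, combine Proposition~\ref{prop-floer} with Theorem~\ref{thm-criterion}.
\end{proof}

\section{Arbitrary fibres}\label{sec:general}

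We now let $M$ be any closed connected symplectic manifold. Cohomology has rational coefficients throughout this section.

\subsection{Families of spheres}
Let $B$ be a simply connected manifold of the homotopy type of a finite complex. Let $Z$ be the space of null-homotopic maps $S^2\to B$ which send $\infty$ to $b_0$. The circle acts by rotating $S^2$ about its poles $0$ and $\infty$. Evaluation at $0$ is invariant, so it defines a map $\ev_0\co Z_{hS^1}\to B$ on the Borel construction.

\begin{prop}\label{prop-spheres}
If $\pi_2(B)$ is finite, then $\ev_0^*\co H^*(B)\to H^*(Z_{hS^1})$ is injective.
\end{prop}
\begin{proof}
In this proof we use spaces of continuous maps, which does not affect weak homotopy types. Let $\cD$ be the space of maps from the disc to $B$, and $\cD_0$ the subspace of those which send the centre to $b_0$. Restriction to the boundary is an equivariant fibration $\cD\to\widetilde{\cL B}$, whose fibres have rational homology of finite type. Cutting $S^2$ along its equator identifies $Z$ with the fibre product of $\cD$ and $\cD_0$ over $\widetilde{\cL B}$.

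The spaces $\cD$ and $\cD_0$ retract equivariantly to $B$ and to $b_0$. Passing to Borel constructions, we obtain a homotopy fibre product
\[
Z_{hS^1}\simeq(B\times\CP^\infty)\times^h_{\tY}\CP^\infty,
\]
in which the projection to $B$ is $\ev_0$ and the last factor maps to $\tY$ by $\iota_0$. Since $\tY$ is simply connected, the Eilenberg--Moore theorem \cite[Sections~7 and~15]{FHT} gives a quasi-isomorphism of rational polynomial de Rham algebras
\[
A(B\times\CP^\infty)\otimes^{\mathbb L}_{A(\tY)}A(\CP^\infty)\simeq A(Z_{hS^1}).
\]

By Proposition~\ref{prop-localization} with $q=0$, the map $A(\tY)\to A(\CP^\infty)$ becomes a quasi-isomorphism after inverting a cocycle representing $u$. Localization commutes with derived tensor products. Hence
\[
H^*(B)[u^{\pm1}]\to H^*(Z_{hS^1})[u^{-1}]
\]
is an isomorphism, and the result follows.
\end{proof}

\subsection{The Seidel correspondence in families}
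We use parametrized Gromov--Witten invariants, which are constructed for all closed symplectic manifolds by L\^e and Ono \cite{LO}, in the following form. Let $Q\to Y$ be a bundle of closed symplectic manifolds over a closed connected oriented manifold, and let $A$ be a monodromy-invariant class in the second homology of the fibre. Consider the virtual class of the space of two-pointed genus zero stable maps to the fibres in class $A$. Its image under evaluation is Poincar\'e dual to a class
\begin{equation}\label{eq:Gamma}
\Gamma_A\in H^*(Q\times_YQ).
\end{equation}
The restriction of $\Gamma_A$ to a fibre $Q_y\times Q_y$ is the ordinary two-point Gromov--Witten class of $Q_y$.

The next proposition adapts the argument of \cite{LMP,LM} to a nontrivial bundle of spheres.

\begin{prop}\label{prop-seidel}
Let $S\to Y$ be a principal circle bundle over a closed connected oriented manifold. Let $P=S\times_{S^1}S^2$, with polar sections $s_0$ and $s_\infty$. Suppose that $g\co P\to B$ is null-homotopic on each fibre and that $g\circ s_\infty$ is constant. Then $(g\circ s_0)^*E$ c-splits.
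\end{prop}
\begin{proof}
We may assume that $g$ is smooth. Let $Q=g^*E$, and let $\tau$ be the pullback to $Q$ of a closed extension of $\omega$ to $E$. Choose a closed $2$-form $\eta$ on $P$ which is an area form on each fibre. For large $R$, the closed form $\tau+R\eta$ is symplectic on the fibres of $Q\to Y$. A null-homotopy of $g$ on a fibre identifies $Q_y$ with $M\times S^2$ as a Hamiltonian fibration. Under this identification $[\tau]$ is pulled back from $[\omega]$, and the symplectic form is deformation equivalent to a product form.

Let $A=[\mathrm{pt}\times S^2]$. Consider a product almost complex structure, and a stable map which has degree one over $S^2$ and on which $\tau$ integrates to zero. Its projection to $M$ has zero area, so it is constant. Thus $A$ is the only class with these two properties which can have non-zero Gromov--Witten invariants. The curves in class $A$ are the spheres $\{m\}\times S^2$. They are regular, so the two-point class of $A$ is dual to $\Delta_M\times S^2\times S^2$, and is non-zero.

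The monodromy of $Q\to Y$ preserves the degree over $S^2$, the class $[\tau]$, and the Gromov--Witten invariants. It therefore fixes $A$, and the class $\Gamma_A$ of Equation~\eqref{eq:Gamma} is defined.

Write $Q_0$ and $Q_\infty$ for the restrictions of $Q$ to the two sections. Since $Q_\infty=Y\times M$, we can restrict $\Gamma_A$ to
\[
Q_0\times_YQ_\infty=Q_0\times M.
\]
Expand this restriction as $\sum_j\gamma_j\times\beta_j$, where the $\beta_j$ form a basis of $H^*(M)$ and $\gamma_j\in H^*(Q_0)$. Over a point of $Y$, it is the class of the diagonal in $M\times M$. By Poincar\'e duality, the classes $\gamma_j$ restrict to a basis of $H^*(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-general-fibre}]
\textbf{Step 1: Simply connected bases with finite $\pi_2$.}
Let $B$ be as in Proposition~\ref{prop-spheres}, and suppose that $\pi$ does not c-split. Let $\theta\in H^r(B)$ be a non-zero entry of the first non-zero differential. By that proposition, $\ev_0^*\theta\neq0$. Rational homology is spanned by the classes of closed oriented manifolds. Hence there is a map from a closed connected oriented manifold $Y$ to $Z_{hS^1}$ under which $\ev_0^*\theta$ remains non-zero.

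Such a map gives a circle bundle $S\to Y$ and an equivariant map $S\to Z$. This is the same as a map $g\co P\to B$ satisfying the hypotheses of Proposition~\ref{prop-seidel}, and by construction $(g\circ s_0)^*\theta\neq0$. The fibration $(g\circ s_0)^*E$ therefore has $d_r\neq0$, which contradicts that proposition.

\medskip
\textbf{Step 2: Reduction to Step 1.}
By Lemma~\ref{lem-base-change}, we may assume that the base is a finite complex $X$. Let $f\co X\to BG$ be the classifying map. Let $\Pi$ be the quotient of $\pi_2(BG)=H_2(BG;\bZ)$ by its torsion subgroup, and let $o\in H^2(X;\Pi)$ be the pullback of the tautological class. By hypothesis, $o$ maps to zero in $\Hom(H_2(X;\bZ),\Pi)$. Hence it lies in $\Ext(H_1(X;\bZ),\Pi)$.

This group is pulled back from the torsion subgroup of $H_1(X;\bZ)$, under any retraction onto that subgroup. The class $o$ therefore vanishes on the finite cover $X'\to X$ defined by such a retraction. Finite covers are injective on rational cohomology, so it suffices to treat $X'$.

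The classifying map of $X'$ lifts to the homotopy fibre $\widehat B$ of $BG\to K(\Pi,2)$. This space is simply connected, and $\pi_2(\widehat B)$ is a torsion group. Attach finitely many $2$-cells to $X'$ to obtain a simply connected complex $X''$ mapping to $\widehat B$. The group $\pi_2(X'')$ is finitely generated, so the kernel of $\pi_2(X'')\to\pi_2(\widehat B)$ has finite index. Attach $3$-cells along finitely many generators of this kernel. The result is a finite simply connected complex with finite $\pi_2$, over which the fibration extends. Step~1 applies to a regular neighbourhood of this complex, and the fibration over $X'$ c-splits by Lemma~\ref{lem-base-change}.
\end{proof}

\subsection{A remark on the remaining case}\label{sec:remark}

\begin{rem}
Theorem~\ref{thm-criterion} holds for every closed fibre. Spherical nonnegativity was used only in the proof of Proposition~\ref{prop-floer}, to exclude spheres of negative Chern number from families of arbitrary dimension. Hence the conjecture holds for every $M$ for which the conclusion of that proposition holds. We expect that virtual counts of the spaces $\cM(\sigma;x,y)$ and $\cN(\sigma;x)$, for instance by the methods of \cite{Pardon}, give this conclusion in general. The construction of \cite{Pardon} is written for a fixed fibre over a parametrized cylinder, and we have not carried out its extension to the present setting.
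\end{rem}

\end{document}
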